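# Evolution of a Bose–Einstein condensate and its thermal cloud after release from the trap — A rigorous approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the one-particle density matrix of a dilute Bose gas that is prepared in its exact Gibbs state in an isotropic harmonic trap and then released. The temperature is a fixed fraction of the critical one, so the condensate and the thermal cloud are both macroscopic. In the Gross–Pitaevskii limit we prove that the condensate follows the nonlinear Gross–Pitaevskii equation while the cloud expands freely, with an error $o(N)$ in trace norm. For a class of interactions that includes hard spheres, the error is uniform over all times, so the result covers time-of-flight images.

---

Condensation in atomic gases was first identified from images taken after the trap had been turned off [1]. These show a narrow peak on a broad thermal background. Nakamura and Yamanaka [2] calculated both components for short times. They made the Bogoliubov replacement and kept the interaction terms linear in the excitations, without bounding the remainder. Here we derive the distribution from the $N$-body Schrödinger equation, with the full nonlinearity and a controlled error.

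In units with $\hbar$, the mass and the trap frequency equal to one, the trapped bosons have the Hamiltonian
$$H_B=\sum_{i=1}^N h_i+\sum_{i<j}N^2v\big(N(x_i-x_j)\big),\qquad h=\tfrac12(-\Delta+x^2).\tag{1}$$
The potential $v:\mathbb R^3\to[0,\infty]$ is radial and vanishes for $|x|>R$. We assume that, for some $\kappa\ge0$,
$$|x|^{2-\kappa}v(x)\ \text{ is nonincreasing in }|x|.\tag{2}$$
Every nonincreasing potential satisfies this with $\kappa=2$. Hard spheres and truncated powers $|x|^{-n}$, $n\ge2$, satisfy it with $\kappa=0$. Operators are defined by their quadratic forms. The scattering length $a$ is defined by $(-\Delta+v)f=0$, with $f=1-a/|x|$ for $|x|>R$. The scaling in (1) is the Gross–Pitaevskii (GP) limit.

For completely condensed initial states, the GP equation was derived by Erdős, Schlein and Yau [3]. Later work gave rates and norm approximations [4,5], and also time-uniform bounds and increasingly steep potentials [4,6]. These results exclude a macroscopic thermal cloud. Near the critical temperature, Deuchert, Seiringer and Yngvason [7] solved the *equilibrium* problem for (1).

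The closest dynamical result is that of Caporaletti, Deuchert and Schlein [8]. They obtained a Hartree condensate and a free cloud for mean-field interactions $N^{-1}v(x)$. Their theorem concerns perturbations of quasi-free states in traps $|x|^s$ with $s\le3/2$. Its error is a power of $N$ times a triple exponential of time. To our knowledge, the release of the interacting Gibbs state in the GP limit has not been treated before, even for short times.

Our proof uses several known ideas: the lens transform [9], Dyson's nearest-neighbour treatment of strong repulsion [10], relative entropy and modulated energies [11], and Pickl's counting of excitations with corrections built from the scattering solution [4,12]. The difficulty is that the cloud has energy of order $N^{4/3}$, whereas the condensate must be controlled to accuracy $o(N)$. We therefore modulate a free energy instead of the energy.

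We begin with the trapped gas. Let $T\ge1$ and $T_c=(N/\zeta(3))^{1/3}$, and suppose that $(T/T_c)^3\to1-m$ with $0<m\le1$. A state $\Gamma$ has entropy $S$ and one-particle density matrix $\gamma$, with $\operatorname{Tr}\gamma=N$. For a positive one-particle operator $K$, the Gibbs variational principle on Fock space gives
$$\operatorname{Tr}K\gamma-TS\ \ge\ \Omega[K]:=T\operatorname{Tr}\ln(1-e^{-K/T}).\tag{3}$$
The ideal cloud $\gamma_T=(e^{h/T}-1)^{-1}$ satisfies $\operatorname{Tr}\gamma_T=(1-m)N+o(N)$, $\operatorname{Tr}\gamma_T^2\lesssim T^3$ and $\|\gamma_T\|\le T$. The GP functional is
$$\mathcal E(\varphi)=m\langle\varphi,h\varphi\rangle+2\pi am^2\!\int|\varphi|^4,\qquad\|\varphi\|=1.\tag{4}$$
Of the initial states we require only finite energy and, for some normalized Schwartz function $\varphi_0$,
$$\operatorname{Tr}H_B\Gamma-TS\le\Omega[h]+N\mathcal E(\varphi_0)+o(N),\qquad\langle\varphi_0,\gamma\varphi_0\rangle=mN+o(N).\tag{5}$$

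For $0<m<1$, the canonical Gibbs state of $H_B$ satisfies (5) with $\varphi_0$ the minimizer of (4), which is a Schwartz function. Indeed, Theorem 1.1 of [7] states that $\gamma/N\to m|\varphi_0\rangle\langle\varphi_0|$ in operator norm, and that the free energy of $H_B-\frac32N$ is
$$F_0+N\mathcal E(\varphi_0)-\tfrac32mN+o(N).$$
Here $F_0=T\sum_{n\ne0}\ln(1-e^{-(\varepsilon_n-3/2)/T})+O(T\ln N)$ is the ideal free energy, and $\varepsilon_n$ are the eigenvalues of $h$. Shifting the levels by $3/2$ gives $\Omega[h]=F_0+\frac32(1-m)N+o(N)$, and (5) follows.

At $t=0$ the trap is removed, and the state evolves with $H=H_B-\frac12\sum x_i^2$. Let $\psi_t$ solve
$$i\partial_t\psi_t=-\tfrac12\Delta\psi_t+4\pi am|\psi_t|^2\psi_t,\qquad\psi_0=\varphi_0.\tag{6}$$
This solution is global, and smooth in $t$ with values in Schwartz space [13]. We shall prove that
$$\sup_{0\le t<t_1}\frac1N\Big\|\gamma(t)-mN|\psi_t\rangle\langle\psi_t|-e^{it\Delta/2}\gamma_Te^{-it\Delta/2}\Big\|_1\longrightarrow0\tag{7}$$
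for every finite $t_1$, and for $t_1=\infty$ if $\kappa=0$. We first control the cloud, then the collisions, and then the fluctuations of the density. A Gronwall argument joins the three estimates.

It suffices to treat regular potentials. Write $v=|x|^{\kappa-2}u(|x|)$. Let $u_k(s)$ be the average of $\min(u,k)$ over $[s,s+1/k]$, taken with a fixed smooth weight rescaled to that interval. The potentials $v_k=|x|^{\kappa-2}u_k$ satisfy (2) and increase to $v$ almost everywhere, and their scattering lengths tend to $a$. Also $v_k$, $x\cdot\nabla v_k$ and $(x\cdot\nabla)^2v_k$ are $O(|x|^{-2})$.

By monotone convergence of forms [14], the corresponding evolutions of a finite-energy state converge to the true one at fixed $N$ and $t$. Condition (5) persists because $v_k\le v$. Since (7) can be tested along arbitrary sequences $t_N$, we may replace $v$ by $v_{k(N)}$ with $k(N)$ growing rapidly. This is harmless because all constants below depend on the potential only through $R$ and $\kappa$.

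Put $t=\tan\tau$ and $(L_t\varphi)(x)=(\cos\tau)^{3/2}e^{ix^2\sin\tau\cos\tau/2}\varphi(x\cos\tau)$. Then $e^{it\Delta/2}=L_te^{-i\tau h}$. Removing $L_t$ from every particle, and writing $\psi_t=L_t\varphi$, turns the two evolutions into
$$i\dot\Psi=\Big(\sum_ih_i+\sum_{i<j}v_\tau(x_i-x_j)\Big)\Psi,\qquad i\dot\varphi=(h+g\nu)\varphi.\tag{8}$$
Dots denote $\tau$-derivatives, and
$$v_\tau(x)=M^2v(Mx),\qquad M=\frac N{\cos\tau},\qquad g=4\pi a\cos\tau,\qquad\nu=m|\varphi|^2.$$
By Hardy's inequality the many-body forms in (8) have a common domain and are $C^2$ in $\tau$. Hence the solution stays in that domain and obeys the energy identity [15]. Condition (2) gives
$$\dot v_\tau=\tan\tau\,(2v_\tau+x\cdot\nabla v_\tau)\le\kappa\tan\tau\;v_\tau.\tag{9}$$
From now on $\gamma$ refers to the transformed state. Since $\gamma_T$ commutes with $h$, (7) says that $\gamma_c:=(\gamma-\gamma_T)/N$ is close to $m|\varphi\rangle\langle\varphi|$.

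We represent a mixed state by a normalized symmetric function $\Psi$ with values in $\ell^2$. We write $x=x_1$, $X=(x_2,\dots,x_N)$ and $\Psi_X=\Psi(\cdot,X)$. One-particle operators and $\nabla$ act on $x$. We put $\langle A\rangle=\langle\Psi,A\Psi\rangle$ and $\hat A=\sum_{i=1}^NA_i$, and $\mathbb E$ is the average with weight $|\Psi|^2$. The indices $j,k$ run from $2$ to $N$, and $w_j$ means $w(x-x_j)$. Set
$$V=\sum_j(v_\tau)_j,\qquad Q(\Psi',\Psi'')=\langle\Psi',(h+\tfrac12V)\Psi''\rangle,$$
$$p=|\varphi\rangle\langle\varphi|,\qquad q=1-p,\qquad\alpha=m-\langle p\rangle.$$
For now $\tau$ lies in a fixed interval $[0,\tau_1]$ with $\tau_1<\pi/2$, and all estimates are uniform there.

Let us first control the cloud. The quantity $e_T=(TS+\Omega[h])/N$ is constant in time. Put $e=Q(\Psi,\Psi)-e_T$. By (3), $e\ge\frac12\langle V\rangle$, so (9) gives $\dot e=\frac12\langle\dot V\rangle\le\kappa\tan\tau\;e$. Using (5), and then (3) with $K=h/2$ and $|\Omega[h/2]|\lesssim T^4$, we find
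$$0\le e\lesssim(\cos\tau)^{-\kappa},\qquad\langle h\rangle\lesssim N^{1/3}.\tag{10}$$

Locally the kinetic energy is much smaller. Let $\lambda=(1+x^2)^{-1}$, so that $|\nabla\lambda|\le\lambda$, and define $h'\ge h/2$ by
$$\langle u,h'u\rangle=\langle u,hu\rangle-\tfrac14\|\lambda\nabla u\|^2.$$
This is a uniformly elliptic operator in divergence form with a nonnegative potential. Nash's bound [16] therefore gives $e^{-sh'}(x,x)\lesssim s^{-3/2}$. If $h'u=\varepsilon u$, testing against $\lambda^2u$ gives $\|\lambda\nabla u\|^2\lesssim\varepsilon\|\lambda u\|^2$. Use the ideal Gibbs state of $h'$ as a trial state for $\Omega[h]$. Since $\varepsilon/(e^{\varepsilon/T}-1)\le Te^{-\varepsilon/2T}$,
$$\Omega[h]-\Omega[h']\le\operatorname{Tr}\,(h-h')(e^{h'/T}-1)^{-1}\lesssim T\!\int\lambda^2e^{-h'/2T}(x,x)\,dx\lesssim T^{5/2}=o(N).\tag{11}$$
Hence (3) with $K=h'$ yields
$$\|\Psi\|_*^2:=\|\lambda\Psi\|^2+\|\lambda\nabla\Psi\|^2\lesssim1+e.\tag{12}$$

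The same bound on $e$ prevents the cloud from losing particles. Let $\Gamma_0$ be the grand canonical ideal state with density matrix $\gamma_T$. The relative entropy satisfies $S(\Gamma|\Gamma_0)\le Ne/T$. For a one-particle projection $P$ and $0<s\le1$, put $A=s(\operatorname{Tr}P\gamma_T-\hat P)$. Then
$$\operatorname{Tr}\Gamma_0e^A=\frac{e^{s\operatorname{Tr}P\gamma_T}}{\det\big(1+(1-e^{-s})P\gamma_TP\big)}\le e^{Cs^2T^3}.$$
The entropy inequality gives $\langle A_+\rangle\le S(\Gamma|\Gamma_0)+\ln(1+\operatorname{Tr}\Gamma_0e^A)$. Taking $s=N^{-1/6}$, we obtain
$$\big\langle(\operatorname{Tr}P\gamma_T-\hat P)_+\big\rangle=o(N)\quad\text{uniformly in }P,\tag{13}$$
when $m<1$. When $m=1$, (13) is trivial because $\operatorname{Tr}\gamma_T=o(N)$.

Choosing $P$ to be the negative spectral projection of $\gamma_c$ shows that the negative part of $\gamma_c$ has trace $o(1)$. Moreover $\operatorname{Tr}\gamma_c=m+o(1)$ and $\operatorname{Tr}q\gamma_cq=\alpha+o(1)$. The Schwarz inequality for the off-diagonal blocks gives
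$$\alpha\ge-o(1),\qquad\|\gamma_c-mp\|_1\lesssim|\alpha|^{1/2}+o(1).\tag{14}$$
Our task is thus to prove $\alpha\to0$. Choosing $P=q$ in (13) gives $\langle(\hat p/N-m)_+\rangle=o(1)$. Together with $\operatorname{Tr}\lambda^2\gamma_T\lesssim T^{3/2}$, these facts imply
$$\langle(\hat p/N-m)^2\rangle\le\alpha+o(1),\qquad\|\lambda q\Psi\|^2\le\alpha+o(1).\tag{15}$$

We also need a lower bound that survives a small change of $q\Psi$. For any function $r$, not necessarily symmetric,
$$\|r-q\Psi\|\lesssim N^{-17/20}\quad\Longrightarrow\quad\langle r,h'r\rangle\ge e_T-o(1).\tag{16}$$
To prove it, let $\Lambda=N^{1/2}$, $h''=\min(h',\Lambda+h'/N)$ and $K=qh''q+p/N$. By (10),
$$\langle r,h'r\rangle\ge\langle q\Psi,\min(h',\Lambda)q\Psi\rangle-o(1)\ge\langle K\rangle-o(1).$$
Compression to the range of $q$ can only raise eigenvalues, so
$$\Omega[K]\ge\Omega[h'']-CT\ln N\ge\Omega[h']+\Omega[\Lambda+h'/N]-CT\ln N.$$
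The middle term is $O(Te^{-\Lambda/T}(NT)^3)=o(1)$. Now (3) and (11) give (16).

We turn to the collisions. Put $\ell=N^{-9/10}$ and $\delta=N\ell^{3/2}$. Then $\delta N^{1/6}\to0$, and $v_\tau$ is supported in $|x|<\ell/2$ for large $N$. Let $d_j$ be the distance from $x_j$ to the nearest other point of $X$, and define
$$\chi_j=\min\{1,(d_j/\ell-2)_+\},\qquad Y=\max_j\,(1-\chi_j)\min\{1,(2-2|x-x_j|/\ell)_+\}.\tag{17}$$
If $\chi_j>0$, the ball of radius $\ell$ about $x_j$ is disjoint from all the other such balls. Let $N_b$ be the number of $j$ with $d_j\le3\ell$. The function $Y$ is $C/\ell$-Lipschitz in $(x,X)$ and vanishes outside the corresponding $N_b$ balls.

By the Hölder and Sobolev inequalities and (10), a given particle has a neighbour within $4\ell$ with probability $\lesssim(N\ell^3)^{2/3}N^{1/3}=N\ell^2$. In particular,
$$\mathbb EN_b\lesssim N^2\ell^2=\delta^2/\ell.\tag{18}$$

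Let $\theta\in\{0,1\}$. Let $w$ be a real radial function of $x$, depending on $\tau$, such that
$$\dot w=w^{(1)}+\operatorname{div}w^{(2)},\qquad w,\,w^{(1)},\,w^{(2)}\text{ are supported in }|x|\le\ell\text{ with }L^2\text{ norms}\lesssim\ell^{3/2}.\tag{19}$$
Our two choices of $w$ will lie in $H^1$ with $\Delta w\in L^{6/5}$, which justifies the integrations by parts. No bound on these norms is needed in this step. Define
$$F=\theta(1-Y)+\sum_j\chi_jw_j,\qquad U=\sum_j\chi_j\big[\theta v_\tau+(v_\tau-\Delta)w\big]_j.\tag{20}$$
On the support of $(v_\tau)_j$ we have exactly $F=\chi_j(\theta+w_j)$. Also, for every $X$,
$$\|F-\theta\|_{L^2(dx)}\lesssim(N\ell^3)^{1/2}=N^{-17/20}.$$
For a Schwartz function $J$, smooth in $\tau$, we study the amplitude $\Phi(X)=\int F\bar J\Psi\,dx$. We test its equation against functions $\Xi(X)$ satisfying
$$|\Xi(X)|\lesssim\|\Psi_X\|,\qquad\sum_k\|\nabla_k\Xi\|^2\lesssim N^{4/3}.\tag{21}$$

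Integrate by parts in $x$ in the terms containing $\nabla w_j$. Use $\mathbb E\int|\nabla Y|^2dx\lesssim\ell\,\mathbb EN_b\lesssim\delta^2$ for the term containing $\nabla Y$. For any $\Psi'$ this gives
$$Q(FJ\Xi,\Psi')=\langle(\theta h+\tfrac12U)J\Xi,\Psi'\rangle+O(\delta)\big(\|\Psi'\|+\|\nabla\Psi'\|\big).\tag{22}$$
For $\Psi'=\Psi$ the error is $O(\delta N^{1/6})=o(1)$.

Let $\mathfrak h_N$ and $\mathfrak h_{N-1}$ be the forms of the Hamiltonian in (8) for all the particles and for the particles $X$, respectively. Then
$$\mathfrak h_N(FJ\Xi,\Psi)-\mathfrak h_{N-1}(\Xi,\Phi)=Q(FJ\Xi,\Psi)+\frac12\int\bar J\Big[VF\bar\Xi\Psi+\sum_k\nabla_kF\cdot(\bar\Xi\nabla_k\Psi-\Psi\nabla_k\bar\Xi)\Big].\tag{23}$$
We claim that the last term equals $\frac12\langle UJ\Xi,\Psi\rangle+o(1)$. Write
$$\nabla_kF=\chi_k\nabla_kw_k+D_k,\qquad D_k=-\theta\nabla_kY+\sum_jw_j\nabla_k\chi_j.$$

For the first piece, use
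$$\chi_k(\bar\Xi\nabla_k\Psi-\Psi\nabla_k\bar\Xi)=\nabla_k(\chi_k\bar\Xi\Psi)-\Psi\,(2\chi_k\nabla_k\bar\Xi+\bar\Xi\nabla_k\chi_k).$$
The total derivative, integrated by parts in $x_k$, combines with $VF$ to give $\frac12\langle UJ\Xi,\Psi\rangle$. In the remainder, write $\nabla_kw_k=-\nabla w_k$ and move this derivative onto $\bar J\Psi$. The supports for different $k$ are disjoint, so the result is
$$\lesssim(\ell^3N^{4/3}+\ell\,\mathbb EN_b)^{1/2}N^{1/6}\lesssim\delta N^{1/6}.$$

For the second piece, the Lipschitz bounds and (19) give
$$\int|D_k|^2dx\lesssim\ell,\qquad\sum_k\int|D_k|^2dx\lesssim\ell N_b.\tag{24}$$
Let $I_{ik}$ be the indicator that $|x_i-x_k|\le4\ell$ and that at most one other particle is closer to $x_i$ than $\ell/2$. Then $D_k=0$ unless $I_{1k}=1$. Indeed, $F$ depends only on the particles within $4\ell$ of $x$, and it vanishes locally when two of them are closer to $x$ than $\ell/2$.

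Cover a ball of radius $4\ell$ by a fixed number of sets of diameter less than $\ell/2$. Each set contains at most two of the particles counted by $I_{ik}$, so $\sum_{i\ne k}I_{ik}\le C$. Permutation symmetry now gives
$$\sum_k\int I_{1k}|\nabla_k\Psi|^2=\int\sum_{i\ge2}I_{i1}|\nabla\Psi|^2\lesssim N^{1/3},\qquad\sum_k\int I_{1k}|\Psi|^2\lesssim N\ell^2.\tag{25}$$
By the Schwarz inequality, the two terms containing $D_k$ are bounded by $(\ell\,\mathbb EN_b\,N^{1/3})^{1/2}$ and $(\ell N^{4/3}N\ell^2)^{1/2}$. Both are $O(\delta N^{1/6})$, which proves the claim.

The amplitude $\Phi$ itself satisfies (21). This follows from (24) and
$$\nabla_k\Phi=\int\big[F\bar J\nabla_k\Psi+D_k\bar J\Psi+\chi_kw_k\nabla(\bar J\Psi)\big]dx.$$
By (19), the term with $\dot F$ contributes only $O(\delta N^{1/6})$ to $\langle\Xi,\dot\Phi\rangle$. Therefore
$$i\langle\Xi,\dot\Phi\rangle=\mathfrak h_{N-1}(\Xi,\Phi)+\langle\Xi,\Phi^\sharp\rangle+o(1),\qquad\Phi^\sharp(X)=\langle\theta(hJ-i\dot J)+UJ,\Psi_X\rangle.$$
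If $\Phi'$ is a second amplitude of this kind, the terms $\mathfrak h_{N-1}$ cancel and we obtain
$$i\partial_\tau\langle\Phi',\Phi\rangle=\langle\Phi',\Phi^\sharp\rangle-\langle\Phi'^\sharp,\Phi\rangle+o(1).\tag{26}$$

Now we choose $w$. Let $f_\tau$ and $a_\tau$ be the scattering solution and scattering length of $v_\tau$. Then $0\le f_\tau\le1$, $|\nabla f_\tau|\le a_\tau/|x|^2$, $\dot f_\tau=\tan\tau\,x\cdot\nabla f_\tau$, and
$$\int\big(|\nabla f_\tau|^2+v_\tau f_\tau^2\big)=4\pi a_\tau,\qquad\int\dot v_\tau f_\tau^2=4\pi\dot a_\tau.$$
The second identity follows by differentiating the first, since $f_\tau$ is a minimizer. Let $\eta$ be a fixed smooth radial probability density, rescaled to the shell $\ell/2\le|x|\le\ell$. Put $b_0=(\eta*|\cdot|^{-1})(0)$ and $b=b_0-\eta*|\cdot|^{-1}$. Thus $b=0$ for $|x|\le\ell/2$, and $b=b_0-1/|x|$ for $|x|\ge\ell$. With $c=(1-a_\tau b_0)^{-1}$ and $\tilde g=4\pi Nca_\tau$,
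$$\tilde f=c\,(f_\tau-a_\tau b)\quad\text{satisfies}\quad(v_\tau-\Delta)\tilde f=\tilde g\eta/N,\qquad\tilde f=1\text{ for }|x|\ge\ell.\tag{27}$$
Here $c=1+O(1/N\ell)$, and both $\tilde g-g$ and its $\tau$-derivative are $o(1)$. Moreover, $|\tilde f-1|+|\partial_\tau\tilde f|\lesssim1/(N|x|)$, uniformly for all $\tau<\pi/2$.

The first choice is $\theta=1$, $w=\tilde f-1$. It satisfies (19) and gives $U=\tilde g\rho$, where
$$\rho=\frac1N\sum_j\chi_j\eta_j$$
is the smeared density of the particles $X$.

The second choice is $\theta=0$, $w=\partial_\tau\tilde f$. It also satisfies (19), because $\dot w-\tan\tau\,\operatorname{div}(xw)$ is supported in $|x|\le\ell$ and is $O(1/N|x|)$. Differentiating (27) gives
$$U=(\partial_\tau\tilde g)\rho-\sum_j\chi_j(\dot v_\tau\tilde f)_j.$$

To use these formulas we need a bound on $\rho$. Let $G_\mu=e^{-\mu|x|}/4\pi|x|$. For $\mu\ge2$,
$$\mathbb E\iint(\lambda\rho)(y)\,G_\mu(y-y')\,(\lambda\rho)(y')\,dy\,dy'\lesssim\frac1\mu+\frac1{N\ell}.\tag{28}$$
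The terms $j=k$ give $1/N\ell$. Since $\lambda(y')\le e^{|y-y'|}\lambda(y)$, the other terms are bounded by $C\,\mathbb E\,\lambda(x_2)^2(\eta*G_{\mu-1}*\eta)(x_2-x_3)$. By Sobolev's inequality this is $\lesssim\|G_{\mu-1}\|_{3/2}\|\Psi\|_*^2\lesssim1/\mu$.

For a real function $u(x,X)$ write $\|u\|_-^2=\mathbb E\|\lambda u\|_{H^{-1}(dx)}^2$. This is the expression in (28) with kernel $G_1$. Since $G_1\le4G_2$ as operators, $\|\rho\|_-\lesssim1$. Duality gives, whenever $|\Xi(X)|\lesssim\|\Psi_X\|$,
$$|\langle uJ\Xi,\Psi'\rangle|\lesssim\|u\|_-\|\Psi'\|_*.\tag{29}$$

We write $\doteq$ for equality up to $o(1)$ after integration over any $\tau$-interval. Apply (26) with the first choice in both amplitudes. By (29) we may then replace $\tilde g$ by $g$, and each amplitude by its value for $F=1$. For every finite sum $B$ of operators $|J'\rangle\langle J|$, this yields
$$\partial_\tau\langle B\rangle\doteq\big\langle\dot B+i[h+g\rho,B]\big\rangle.\tag{30}$$

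Next we decompose the energy. From here on, $F$ and $\Phi$ refer to the first choice with $J=\varphi$. Put
$$\Theta=F\varphi\Phi,\qquad r=\Psi-\Theta,\qquad A^\flat=A-qAq.\tag{31}$$
Then $\|\Theta-p\Psi\|=\|r-q\Psi\|\lesssim N^{-17/20}$. Also $\|\nabla\Theta\|\lesssim1$, by (18) and $\|\nabla\tilde f\|^2\lesssim1/N$. On the support of $\eta$ we have $|\tilde f-1|\lesssim1/N\ell$, so
$$\mathbb E\int\rho\,|1-F|\,dx\lesssim\frac1{N\ell}+\frac{\mathbb EN_b}N=o(1).$$
Expand $Q(\Psi,\Psi)=Q(r,r)+2\operatorname{Re}Q(\Theta,\Psi)-Q(\Theta,\Theta)$, and use (22) with $\Psi'=\Psi$ and with $\Psi'=\Theta$. This gives
$$e=Q(r,r)-e_T+\langle h^\flat\rangle+\tfrac12g\langle\rho^\flat\rangle+o(1).\tag{32}$$

The rate of change of the energy is expanded in the same way:
$$2\dot e=\langle r,\dot Vr\rangle+2\operatorname{Re}\langle\Theta,\dot V\Psi\rangle-\langle\Theta,\dot V\Theta\rangle.$$
The first term is at most $\kappa\tan\tau\,\langle r,Vr\rangle$ by (9).

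For the second term, apply (26) to $\Phi$ and to the amplitude of the second choice with $J=\varphi$. The latter amplitude is $O(N^{-17/20})\|\Psi_X\|$. Hence the left side of (26) integrates to $o(1)$, and by (29) the term pairing this amplitude with $\Phi^\sharp$ is $o(1)$. What remains is $\langle U\varphi\Phi,\Psi\rangle\doteq0$, with $U$ from the second choice. Since $F=\chi_j\tilde f_j$ on the support of $(v_\tau)_j$, this says
$$\langle\Theta,\dot V\Psi\rangle\doteq\dot g\,\langle p\Psi,\rho\Psi\rangle.$$

For the third term, (9) gives $|\dot v_\tau|\le2\kappa\tan\tau\,v_\tau-\dot v_\tau$. Thus $N\int|\dot v_\tau|\tilde f^2\lesssim1$, while $N\int\dot v_\tau\tilde f^2=\dot g+o(1)$. As $|\varphi|^2$ is Lipschitz and $\mathbb EN_b=o(N)$, the third term is $\dot g\langle p\Psi,\rho p\Psi\rangle+o(1)$. Altogether, after integration in $\tau$ and up to $o(1)$,
$$\dot e\le\tfrac12\kappa\tan\tau\,\langle r,Vr\rangle+\tfrac12\dot g\langle\rho^\flat\rangle.\tag{33}$$

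It remains to compare $\rho$ with $\nu$. Put $\sigma=\rho-\nu$ and $\sigma(A)=\int A\sigma\,dx$. We claim that
$$\|\sigma\|_-^2\lesssim|\alpha|+|\alpha|^{1/2}\|r\|_*+o(1).\tag{34}$$
Split $G_1=G_\mu+(G_1-G_\mu)$ with $\mu$ fixed. By (28), the first part contributes $O(1/\mu)+o(1)$. The second kernel lies between $0$ and $\min(\mu,G_1)$. Its Fourier transform is positive, integrable and at most one. Its contribution is therefore an integral over $\xi$ of $\mathbb E|\sigma(A)|^2$, with $A=\lambda e^{i\xi\cdot x}$.

For bounded Lipschitz $A$, the quantity $\sigma(A)$ differs by $O(\ell+(N_b+1)/N)$ from
$$\frac{\hat A}N-\int A\nu=\langle\varphi,A\varphi\rangle\Big(\frac{\hat p}N-m\Big)+\frac1N\big(\widehat{pAq}+\widehat{qAp}+\widehat{qAq}\big).$$
Dominated convergence permits this replacement under the $\xi$-integral. By Plancherel's theorem and (15), the first term contributes $\lesssim|\alpha|+o(1)$.

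For any bounded $B$, permutation symmetry gives
$$\|\hat B\Psi/N\|^2=\langle B_1^*B_2\rangle+O(1/N)=\|\widehat{B^*}\Psi/N\|^2+O(1/N),\qquad\|\hat B\Psi/N\|\le\|B\Psi\|.$$
So the next two terms contribute $\lesssim\int\|pAq\Psi\|^2d\xi+o(1)\lesssim\|\varphi\lambda q\Psi\|^2+o(1)$, which is controlled by (15). Up to $o(1)$, the last term contributes
$$\big\langle q_1q_2\Psi,\ \lambda(x_1)\lambda(x_2)\,(G_1-G_\mu)(x_1-x_2)\,q_1q_2\Psi\big\rangle.$$
Replacing $q_1\Psi$ by $r$ on the right costs $O(\mu N^{-17/20})$. Hardy's inequality in $x_1$ then bounds the expression by $C\|\lambda q\Psi\|\,\|r\|_*$. Letting first $N\to\infty$ and then $\mu\to\infty$ proves (34).

Let $\mathcal R$ denote any quantity that satisfies, for every $\epsilon>0$,
$$|\mathcal R|\le\epsilon\|\lambda\nabla r\|^2+C_\epsilon|\alpha|+o(1).$$
By (15), (34) and Young's inequality, both $\|\sigma\|_-^2$ and $\|\sigma\|_-\|r\|_*$ are of this type. For Schwartz functions $A,J$ and $|\Xi|\lesssim\|\Psi_X\|$, it follows that
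$$\langle qAq\rangle=\mathcal R,\qquad\langle q\Psi,\sigma J\Xi\rangle=\mathcal R,\qquad\langle p\,\sigma(A)\rangle=m\Big(\langle A\rangle-\int A\nu\Big)+\mathcal R.\tag{35}$$
The first relation follows from (15). For the second, replace $q\Psi$ by $r$ using the bounds after (31), and apply (29). For the third, replace $\sigma(A)$ by the symmetric operator $\hat A/N-\int A\nu$. Symmetry then turns $p$ into $\hat p/N$, and replacing $\hat p/N$ by $m$ costs $C|\alpha|^{1/2}\|\sigma\|_-+o(1)$ by (15).

Since $\rho^\flat=\nu^\flat+p\,\sigma(|\varphi|^2)+p\sigma q+q\sigma p$, we obtain in particular
$$\langle\rho^\flat\rangle=2\langle\nu\rangle-\int\nu^2+\mathcal R.\tag{36}$$

We can now close the argument. Let $h_\varphi=h+g\nu$ and $B=h_\varphi^\flat=h_\varphi p+ph_\varphi q$, which has finite rank. Define the modulated free energy
$$\mathcal M=e-\langle B\rangle+\tfrac12g\int\nu^2.$$
By (5) and (14), $\alpha(0)=o(1)$ and $\mathcal M(0)\le o(1)$. By (32), (35), (36) and (16),
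$$\mathcal M=Q(r,r)-e_T+\mathcal R\ \ge\ \tfrac14\|\lambda\nabla r\|^2+\tfrac12\langle r,Vr\rangle+\mathcal R.\tag{37}$$

The derivation $\partial_\tau+i[h_\varphi,\cdot\,]$ annihilates $p$ and $q$, and maps $B$ to $(\partial_\tau(g\nu))^\flat$. Thus (30) and (35) give
$$\dot\alpha\doteq2g\operatorname{Im}\langle q\Psi,\sigma p\Psi\rangle=\mathcal R,\qquad\partial_\tau\langle B\rangle\doteq\langle\partial_\tau(g\nu)\rangle-2g\operatorname{Im}\langle\Psi,\sigma B\Psi\rangle+\mathcal R.$$
In the last expectation, $\langle q\Psi,\sigma B\Psi\rangle=\mathcal R$ by (35). Also $|\langle p\Psi,\sigma ph_\varphi q\Psi\rangle|\lesssim\|\sigma\|_-\|\lambda q\Psi\|=\mathcal R$. In the remaining term we use $h_\varphi\varphi=i\dot\varphi$:
$$2\operatorname{Im}\langle p\Psi,\sigma h_\varphi p\Psi\rangle=\big\langle p\,\sigma(\partial_\tau|\varphi|^2)\big\rangle=\langle\dot\nu\rangle-\int\nu\dot\nu+\mathcal R.$$
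Hence
$$\partial_\tau\langle B\rangle\doteq\dot g\langle\nu\rangle+g\int\nu\dot\nu+\mathcal R.\tag{38}$$

When (33), (36) and (38) are inserted into $\dot{\mathcal M}$, all explicit terms containing $\nu$ cancel. We are left with
$$\mathcal M(\tau)\le\int_0^\tau\Big(\tfrac12\kappa\tan\tau'\,\langle r,Vr\rangle+\mathcal R\Big)d\tau'+o(1),\qquad\alpha(\tau)=\int_0^\tau\mathcal R\,d\tau'+o(1).\tag{39}$$
By (14) and (37), for a sufficiently large constant $C_0$ the function $y=\mathcal M+C_0\alpha$ satisfies
$$\|\lambda\nabla r\|^2+\langle r,Vr\rangle+|\alpha|\le Cy+o(1).$$
Then (39) reads $y(\tau)\le C\int_0^\tau y+o(1)$. Gronwall's lemma gives $\alpha\to0$ uniformly on $[0,\tau_1]$. By (14), this proves (7) for finite $t_1$.

Finally let $\kappa=0$. Then (10), (12) and (14) hold uniformly on $[0,\pi/2)$. So do (29) and (30) for a fixed Schwartz function $J$, because they use only these bounds and the first choice of $w$. Consequently
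$$\big|\langle|J\rangle\langle J|\rangle_\tau-\langle|J\rangle\langle J|\rangle_{\tau_1}\big|\le C_J(\pi/2-\tau_1)+o(1),\qquad\tau_1\le\tau<\pi/2.$$
Since $\dot g\le0$, the energy of $\varphi$ is nonincreasing. Thus $\|\partial_\tau(e^{i\tau h}\varphi)\|=gm\|\varphi\|_6^3$ is bounded, and $\varphi$ has an $L^2$ limit $\varphi_\infty$ as $\tau\to\pi/2$.

Given $\epsilon>0$, choose a normalized Schwartz function $J$ within $\epsilon$ of $\varphi_\infty$. Then choose $\tau_1$ so that $C_J(\pi/2-\tau_1)\le\epsilon$ and $\|\varphi-J\|\le2\epsilon$ on $[\tau_1,\pi/2)$. On that interval $|\alpha(\tau)|\le|\alpha(\tau_1)|+C\epsilon+o(1)$. Since $\alpha(\tau_1)\to0$ and $\epsilon$ is arbitrary, (7) holds with $t_1=\infty$.

The trace norm controls the $L^1$ norm of the density. With $u_n$ the oscillator eigenfunctions, the particle distribution is therefore
$$n(x,t)=mN|\psi_t(x)|^2+\frac1{(1+t^2)^{3/2}}\sum_n\frac{u_n\big(x/\sqrt{1+t^2}\,\big)^2}{e^{\varepsilon_n/T}-1}+o(N)\quad\text{in }L^1(dx).\tag{40}$$
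Likewise, the momentum distribution is $mN|\hat\psi_t(k)|^2+\sum_nu_n(k)^2/(e^{\varepsilon_n/T}-1)$, up to $o(N)$ in $L^1(dk)$.

We have thus established two results.

(I) For every finite-range interaction satisfying (2) and every fixed $0<T/T_c<1$, the released Gibbs state obeys (7) and (40) on bounded time intervals, with $m=1-(T/T_c)^3$. The same holds for any states satisfying (5). In particular, the occupation of the moving condensate mode remains $mN+o(N)$.

(II) If $|x|^2v(x)$ is nonincreasing, as for hard spheres, these statements are uniform over all $t\ge0$. The time-of-flight image $t^3n(tk,t)$ is then given by
$$mN|\varphi_\infty(k)|^2+\sum_n\frac{u_n(k)^2}{e^{\varepsilon_n/T}-1},$$
with an $L^1$ error that is $o(N)$ however $N$ and $t$ tend to infinity.

The thermal term in (40) agrees with that of [2], apart from a negligible contribution of the mode $n=0$. The condensate term replaces their short-time, linear formula by the solution of (6). No smallness of $a$ is required. This matters in practice, since $a$ is $N$ times the physical scattering length in oscillator units, and the rubidium parameters quoted in [2] give $a\approx10$.

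The result has three limitations. It provides no rate in $N$, whereas the mean-field theorem of [8] does. For $\kappa>0$ it covers only bounded times. It also requires an isotropic trap when the cloud is macroscopic, because only then does the lens transform preserve the ideal thermal state while merely rescaling the interaction. Extending (7) to anisotropic traps near $T_c$ remains open.
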